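\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{properties}[theorem]{Properties}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bba}{\mathbb{A}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbt}{\mathbb{T}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}

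\title[Sprays on quartic hypersurfaces]{Explicit sprays on quartic hypersurfaces and algebraic ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J70, 14M20, 14M15, 32Q56}

\begin{document}

\begin{abstract}
We construct dominating algebraic sprays on a general quartic hypersurface of dimension at least six, out of rational curves on the cubic surfaces residual to its planes. These quartics are therefore algebraically elliptic, which answers Gromov's question on unirational varieties in their case. In dimension at least eleven, the complement of any closed subset of codimension at least two is algebraically elliptic as well.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In his work on the Oka principle \cite{Gro89}, M.~Gromov introduced a substitute for the exponential map of a Lie group. A \emph{dominating spray} on a smooth variety $X$ is a vector bundle $E\to X$ together with a morphism $s\colon E\to X$ such that, for every $x\in X$, the restriction $s\colon E_x\to X$ sends $0$ to $x$ and is smooth at $0$. A variety carrying a dominating spray is called \emph{algebraically elliptic}. Such a variety is unirational, and Gromov asked whether, conversely, every smooth complete unirational variety is algebraically elliptic; see \cite[3.5.E$''$]{Gro89} and the survey \cite{Zai24}.

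A positive answer was obtained for uniformly rational varieties by Arzhantsev, Kaliman and Zaidenberg \cite{AKZ24}, and then for all smooth projective retract rational varieties by Banecki \cite{Ban24}. Outside this class the question has been treated one family at a time. Kaliman and Zaidenberg settled smooth cubic hypersurfaces of dimension at least two \cite{KZ25}. Quartic double spaces \cite{DKZ26a}, several families of Fano threefolds \cite{DKZ26b}, \cite{Zai26a}, and Verra-type varieties and general Gushel--Mukai fourfolds \cite{Zai26b} followed. In the holomorphic category much more is known, since every rationally connected projective manifold is an Oka manifold \cite{ADGWX26}. That theorem does not produce algebraic sprays.

Among hypersurfaces, the first case left open is degree four. A general quartic of dimension $n$ contains a plane exactly when $n\geq 6$, and it is then unirational by a classical argument of Morin; see \cite{HMP98}. On the other hand, a very general quartic admits no decomposition of the diagonal, by Ottem \cite{Ott26} for $n=6$ and by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BGPZ26} for all $n$. It is therefore not retract rational, and Banecki's theorem does not apply to it. We know of no smooth hypersurface of degree greater than three that has previously been shown to be algebraically elliptic.

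This paper answers Gromov's question for the general quartic in the whole range $n\geq 6$. The base field $\Bbbk$ is algebraically closed of characteristic zero.
\medskip

\noindent{\bf Theorem \ref{thm:main}.}{\it\ \
A general quartic hypersurface $X\subset\bbp^{n+1}$ of dimension $n\geq 6$ is algebraically elliptic.}
\medskip

Section \ref{sec:prelim} recalls the local criterion for ellipticity that we use. The sprays are built in Section \ref{sec:constr}, as follows. Given a point $x\in X$ and a plane $\Lambda\subset X$ not containing it, the three-space $\la x,\Lambda\ra$ meets $X$ in $\Lambda$ and a residual cubic surface through $x$. Morin's parametrization uses these surfaces after a base change, which is not allowed here, since a spray must depend regularly on $x$ itself. The only point of the cubic surface that is available in families is $x$. We show that two tangent constructions and one reflection, starting from this point alone, yield rational curves through $x$ in two independent directions. The one hypothesis needed is that $\Lambda$ be \emph{admissible at $x$}, meaning that it meets no line of $X$ through $x$.

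The problem thus becomes that of finding enough admissible planes at \emph{every} point of $X$. This is delicate for $n=6,7$, where the planes do not cover $X$. For $n=6$ they are even rigid and finite in number. We therefore move the planes by moving the equation of $X$. Adding to that equation a cone with vertex $x$ leaves the polars of $x$ unchanged, while the planes are displaced almost independently of one another. Section \ref{sec:planes} makes this independence precise through the notion of a \emph{uniform family} of planes, and Section \ref{sec:main} deduces the following moving lemma, in which $r=\binom{n+2}{3}$.
\medskip

\noindent{\bf Proposition \ref{prop:moving}.}{\it\ \
Let $X$ be a generic complex quartic of dimension $n\geq 6$, let $x\in X$ be any point, and let $\call$ be a family of planes of $X$ that is uniform over a field of definition of $(X,x)$. Then fewer than $257r$ members of $\call$ fail to be admissible at $x$.}
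\medskip

For $n=6$ the bound is $14392$, whereas $X$ contains $3297280$ planes, and a monodromy theorem of Hashimoto and Kadets \cite{HK22} helps to show that they form a uniform family.

The curves we construct can also be made to avoid a given finite set. In Section \ref{sec:compl} this is used to extend to quartics the removal theorem that \cite{DKZ26a} proves for cubics and quartic double spaces.
\medskip

\noindent{\bf Corollary \ref{cor:removal}.}{\it\ \
Let $X$ be a general quartic hypersurface of dimension $n\geq 11$. Then $X\setminus Z$ is algebraically elliptic for every closed subset $Z\subset X$ of codimension at least two.}
\medskip

Our results do not cover every smooth quartic. The method fails, for instance, at the Eckardt points of the Fermat quartic; see Remark \ref{rem:fermat}. Gromov's question remains open in general.

\section{Preliminaries on sprays and polars}
\label{sec:prelim}

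\subsection{Conventions and notation}

Let $V=\Bbbk^{n+2}$ and let $\bbp=\bbp^{n+1}$ be the space of lines in $V$. For a linear subspace $\Lambda\subset\bbp$ we write $\hat\Lambda\subset V$ for the corresponding vector space, and $\la\,\cdot\,\ra$ denotes linear span. A point of a projective space and a vector representing it are often given the same name. If $x$ is a smooth point of a hypersurface $X$, then $T_xX$ is the Zariski tangent space and $\bbt_x$ is the projective tangent hyperplane.

Throughout, $F\in\Sym^4V^*$ is a quartic form and $X=\{F=0\}\subset\bbp$. A property holds for a \emph{general} quartic if it holds on a dense Zariski open subset of $\Sym^4V^*$. When $\Bbbk=\bbc$, we call $F$ and $X$ \emph{generic} if the coefficients of $F$ are algebraically independent over $\bbq$. A constructible condition defined over $\bbq$ holds for a generic quartic if and only if it holds for a general quartic over every $\Bbbk$.

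\subsection{Local sprays}

\begin{definition}
Let $W$ be a smooth variety. A \emph{local spray} on $W$ at $x\in W$ is a morphism $\gamma\colon U\times\bba^1\to W$, where $U$ is an open neighborhood of $x$, such that $\gamma(x',0)=x'$ for all $x'\in U$. Its \emph{velocity} is $\frac{\partial\gamma}{\partial t}(x,0)\in T_xW$.
\end{definition}

The next statement combines Gromov's localization lemma \cite[3.5.B]{Gro89} with the equivalence of ellipticity and subellipticity \cite{KZ24}.

\begin{lemma}[{\cite[Lemma 2.5]{KZ25}}]
\label{lem:local}
Let $W$ be a smooth variety. If, for every $x\in W$, the velocities of the local sprays at $x$ span $T_xW$, then $W$ is algebraically elliptic.
\end{lemma}

\subsection{Polars}

Write $\partial_x$ for the derivative in the direction of a vector $x\in V$. If $F(x)=0$, then
\begin{equation}
\label{eq:taylor}
F(ux+v)=u^3F_{1,x}(v)+u^2F_{2,x}(v)+uF_{3,x}(v)+F(v),
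\qquad F_{j,x}:=\frac{\partial_x^{\,4-j}F}{(4-j)!}.
\end{equation}
The form $F_{j,x}$ has degree $j$, and $\bbt_x=\{F_{1,x}=0\}$ when $X$ is smooth at $x$.

\begin{definition}
For $x\in X$ put
\[
Y_x:=\{F_{1,x}=F_{2,x}=F_{3,x}=0\}\subset\bbp .
\]
A plane $\Lambda\subset X$ is \emph{admissible at $x$} if $\Lambda\cap Y_x=\emptyset$.
\end{definition}

By \eqref{eq:taylor}, the set $X\cap Y_x$ is the union of $x$ and the lines of $X$ through $x$. If $\Lambda$ is admissible at $x$, then $x\notin\Lambda$. Moreover $\Lambda\cap\bbt_x$ is a line, because $F_{2,x}$ and $F_{3,x}$ have a common zero on $\Lambda$.

The following fact is well known; compare \cite[\S 2]{HRS04}.

\begin{lemma}
\label{lem:polars}
If $X$ is a general quartic of dimension $n\geq4$, then $\dim Y_x=n-2$ and $\dim(X\cap Y_x)=n-3$ for every $x\in X$.
\end{lemma}

\begin{proof}
The dimension count is given in Appendix \ref{app:polars}.
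\end{proof}

\section{Constructing sprays from cubic surfaces}
\label{sec:constr}

The tangent and chord constructions used in this section are the classical tools for parametrizing cubics; see \cite{Man86} and \cite{Kol02}. The idea of reflecting a rational curve in order to obtain a spray is that of \cite{KZ25}. What we need is a version for families of possibly singular cubic surfaces with a single section.

\subsection{Chords and tangents}

Let $R$ be a $\Bbbk$-algebra and let $C(v)=B(v,v,v)$ be a cubic form on $R^4$, with $B$ symmetric and trilinear. Define
\begin{equation}
\label{eq:ops}
a*b:=B(a,b,b)\,a-B(a,a,b)\,b,
\qquad
\tau_a(v):=C(v)\,a-3B(a,v,v)\,v .
\end{equation}

\begin{properties}
\label{prop:ops}
Assume that $C(a)=C(b)=0$ and $B(a,a,v)=0$. Expanding by trilinearity gives the following.
\begin{enumerate}[i.]
\item $C(\lambda a+\mu b)=3\lambda\mu\,\big(\lambda B(a,a,b)+\mu B(a,b,b)\big)$. In particular $C(a*b)=0$.
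\item $C(\lambda a+\mu v)=\mu^2\big(3\lambda B(a,v,v)+\mu C(v)\big)$. In particular $C(\tau_a(v))=0$.
\item $(a*b)*b=B(a,b,b)^3\,a$.
\end{enumerate}
\end{properties}

Suppose now that $R=\Bbbk$, and let $S=\{C=0\}\subset\bbp^3$. If $a,b\in S$ are distinct points whose joining line is not contained in $S$, then $a*b\neq0$, and this line cuts on $S$ the divisor formed by $a$, $b$ and $a*b$. We call a point of $S$ \emph{ordinary} if no line contained in $S$ passes through it.

\begin{lemma}
\label{lem:ordinary}
Let $p\in S$ be an ordinary point.
\begin{enumerate}[i.]
\item The surface $S$ is integral, is smooth at $p$, and contains only finitely many lines.
\item The curve $\Gamma_p:=S\cap\bbt_p$ is an integral plane cubic. If $p,v_0,v_1$ is a basis of $\hat\bbt_p$, then $\tau_p(t_0v_0+t_1v_1)\neq0$ for $(t_0,t_1)\neq(0,0)$, and this expression defines a birational morphism $\bbp^1\to\Gamma_p$.
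\item For every nonzero vector $e$, the form $y\mapsto B(y,y,e)$ does not vanish identically on $\Gamma_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Planes and quadrics are covered by lines, so $C$ is nonzero and irreducible. If $p$ were singular, a common zero of $B(p,v,v)$ and $C(v)$ on a plane not containing $p$ would give a line of $S$ through $p$. The union of the lines of $S$ is closed and misses $p$. It therefore has dimension at most one, and i.\ follows.

The curve $\Gamma_p$ is a plane cubic singular at $p$. If it were the sum of a line and a conic, the line would miss $p$. The conic would then be singular at $p$, and so would consist of lines through $p$. Hence $\Gamma_p$ is integral. The binary forms $B(p,v,v)$ and $C(v)$ on $\la v_0,v_1\ra$ have no common zero, because $p$ is ordinary. So $\tau_p$ defines a morphism $\bbp^1\to\Gamma_p$, and projection from $p$ is a rational inverse. This proves ii.

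A quadratic form that vanishes on the integral cubic $\Gamma_p$ vanishes on $\hat\bbt_p$. If $B(y,y,e)$ did so, then $y=p$ would give $e\in\hat\bbt_p$, and $\partial_eC$ would vanish on $\hat\bbt_p$. The curve $\Gamma_p$ would be a cone with vertex $e$, contrary to ii.
\end{proof}

\subsection{Families of pointed cubic surfaces}

\begin{proposition}
\label{prop:cubic}
Let $U$ be a variety, let $C$ be a cubic form in four variables over $\calo(U)$, and let $p$ be a section of $\cals:=\{C=0\}\subset U\times\bbp^3$. Fix $o\in U$ and put $S:=\cals_o$. Assume that $p(o)$ is an ordinary point of $S$, and let $E\subset S\setminus\{p(o)\}$ be a finite set. After shrinking $U$ around $o$, there are two $U$-morphisms $\gamma_1,\gamma_2\colon U\times\bbp^1\to\cals$ such that
\begin{enumerate}[i.]
\item the restriction of $\gamma_i$ to $U\times\{(1:0)\}$ is $p$;
\item the curves $\gamma_i(\{o\}\times\bbp^1)$ do not meet $E$;
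\item their tangent vectors at $(1:0)$ span $T_{p(o)}S$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work on the fiber $S$, and write $p$ for $p(o)$.
\smallskip

\noindent\emph{Step 1: choice of a point $y\in\Gamma_p$.} The vectors $p*e$, for $e\in E$, are nonzero. By Lemma \ref{lem:ordinary}, a general point $y=\tau_p(v)$ of $\Gamma_p$ is ordinary and satisfies
\begin{equation}
\label{eq:y}
B(y,y,p)\neq0,\qquad B(y,y,p*e)\neq0\quad\text{for all }e\in E.
\end{equation}
Fix such a point. Then $p\notin\bbt_y$, and $\Gamma_y$ is an integral cubic spanning $\bbt_y$.
\smallskip

\noindent\emph{Step 2: choice of a point $q\in\Gamma_y$.} Put $z:=p*q$. For general $q\in\Gamma_y$ the following statements hold.
\begin{enumerate}[a.]
\item \emph{The points $p,q,z$ are distinct, $q\notin\bbt_p$, and $z\notin\bbt_y$.} We have $B(p,p,q)\neq0$ because $\bbt_p\neq\bbt_y$, and $B(p,q,q)\neq0$ because this is true for $q=y$. So the three points are distinct. The line containing them meets $\bbt_y$ only at $q$.
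\item \emph{The point $z$ is ordinary.} As $q$ varies, $z$ describes an irreducible curve whose projection from $p$ to $\bbt_y$ is $\Gamma_y$. This curve is not a line, so it meets the lines of $S$ in finitely many points.
\item \emph{We have $B(y,y,z*e)\neq0$ for all $e\in E$.} This expression is a homogeneous polynomial in $q$. Since $p*y=B(p,y,y)\,p$, its value at $q=y$ is $B(p,y,y)^2B(y,y,p*e)$, which is nonzero by \eqref{eq:y}.
\end{enumerate}
Choose a basis $y,w_0,w_1$ of $\hat\bbt_y$ such that $q$ is represented by $\tau_y(w_0)$, and set
\begin{equation}
\label{eq:gamma}
\begin{gathered}
c(t_0,t_1):=\tau_y(t_0w_0+t_1w_1),\qquad q:=c(1,0),\qquad z:=p*q,\\
\gamma(t_0,t_1):=z*c(t_0,t_1).
\end{gathered}
\end{equation}
Since $z$ is ordinary and is not on $\Gamma_y$, the vector $\gamma(t_0,t_1)$ is nonzero for $(t_0,t_1)\neq(0,0)$. Thus $\gamma$ defines a morphism $\bbp^1\to S$. It sends $(1:0)$ to $p$ by Properties \ref{prop:ops}.iii.

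The image of $\gamma$ misses $E$. Indeed, suppose that $z*w=e\in E$ as points, for some $w\in\Gamma_y$. By c.\ the vector $z*e$ is nonzero, so $e\neq z$. The line $\la z,e\ra$ then cuts on $S$ the divisor formed by $z$, $w$ and $e$. Hence $z*e=w\in\bbt_y$, contradicting c.
\smallskip

\noindent\emph{Step 3: the tangent direction.} For general $q$ the map $c$ is an immersion at $(1:0)$. Let $\ell_q\subset\bbt_y$ be its tangent line there, and use primes for $\partial/\partial t_1$ at $(1,0)$. We can write $\gamma=\alpha z+\beta c$, where $\alpha,\beta$ are binary forms, and $\beta(1,0)\neq0$ because $p\neq z$. Therefore
\[
\gamma'\equiv\beta(1,0)\,c'\quad\text{modulo }\la p,q\ra .
\]
The vectors $p,q,c'$ are linearly independent, since $p\notin\bbt_y$. So $\gamma$ is an immersion at $(1:0)$, and its tangent line $m_q$ lies in the plane $\la p,\ell_q\ra$. It also lies in $\bbt_p$, and $q\notin\bbt_p$. Hence $m_q$ is the line joining $p$ to the point $\ell_q\cap\bbt_p$.

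If $m_q$ were independent of the general point $q$, then the tangent lines $\ell_q$ of $\Gamma_y$ would all pass through the fixed point $m_q\cap\bbt_y$. In characteristic zero, the only integral curves with this property are lines. So two general choices of $q$ give independent directions at $p$.
\smallskip

\noindent\emph{Step 4: spreading out.} Let $R=\calo_{U,o}$, and represent the section by a vector $p\in R^4$. The linear form $B(p,p,\cdot)\colon R^4\to R$ is surjective, so the vector $v$ of Step 1 lifts to its kernel. Put $y:=\tau_p(v)\in R^4$. The form $B(y,y,\cdot)$ is also surjective, so $w_0$ and $w_1$ lift to its kernel. Now define $c,q,z,\gamma$ over $R$ by \eqref{eq:gamma}. By Properties \ref{prop:ops},
\[
C(\gamma(t_0,t_1))=0,\qquad \gamma(1,0)=B(p,q,q)^3\,p,
\]
and $B(p,q,q)$ is a unit. The coordinates of $\gamma$ are binary forms of the same degree with no common zero over $o$. Since $\bbp^1$ is proper, they have no common zero over a neighborhood of $o$. Doing this for both choices of $q$ gives $\gamma_1$ and $\gamma_2$.
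\end{proof}

\subsection{Residual cubic surfaces}

\begin{proposition}
\label{prop:criterion}
Let $X\subset\bbp$ be a smooth quartic and let $Z\subsetneq X$ be closed, possibly empty. Suppose that for every $x\in X\setminus Z$ and every hyperplane $H$ of $\bbt_x$ through $x$ there is a plane $\Lambda\subset X$ such that
\begin{enumerate}[i.]
\item $\Lambda$ is admissible at $x$;
\item $\Lambda\cap\bbt_x\not\subset H$;
\item $\la x,\Lambda\ra\cap Z$ is finite.
\end{enumerate}
Then $X\setminus Z$ is algebraically elliptic.
\end{proposition}

\begin{proof}
Let $x,H,\Lambda$ be as in the statement. Choose a neighborhood $U$ of $x$ in $X\setminus(Z\cup\Lambda)$ that lies in a standard affine chart, and use this chart to represent the points of $U$ by vectors. For $x'\in U$, define a cubic form on $\Bbbk\oplus\hat\Lambda$ by
\[
C_{x'}(u,v):=u^2F_{1,x'}(v)+uF_{2,x'}(v)+F_{3,x'}(v).
\]
These forms define a family $\cals\subset U\times\bbp^3$ with the section $p=(1,0)$. Since $F$ vanishes on $\Lambda$, formula \eqref{eq:taylor} gives $F(ux'+v)=u\,C_{x'}(u,v)$. We obtain a morphism
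\[
\pi\colon\cals\longrightarrow X,\qquad (x',(u,v))\longmapsto ux'+v,
\]
which sends $p(x')$ to $x'$ and embeds $S:=\cals_x$ in $\la x,\Lambda\ra$.

The lines of $S$ through $p$ correspond to the points of $\Lambda\cap Y_x$, so $p$ is ordinary. Apply Proposition \ref{prop:cubic} with $E=S\cap\pi^{-1}(Z)$. Since $\bbp^1$ is proper, the morphisms $\pi\circ\gamma_i$ take values in $X\setminus Z$ once $U$ is small enough. Their restrictions to $U\times\{t_0=1\}$ are local sprays on $X\setminus Z$ at $x$. The two velocities span the tangent space at $x$ of the plane $\la x,\Lambda\cap\bbt_x\ra$, and this plane is not contained in $H$.

As $H$ is arbitrary, no hyperplane of $T_xX$ contains all the velocities of local sprays at $x$. Lemma \ref{lem:local} finishes the proof.
\end{proof}

\section{Uniform families of planes}
\label{sec:planes}

In this section $\Bbbk=\bbc$, the quartic $X$ is generic of dimension $n\geq6$, and
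\[
r:=\dim\textstyle\bigwedge^3V=\binom{n+2}{3}.
\]

\subsection{Preliminaries on the scheme of planes}

Let $G\subset\bbp(\bigwedge^3V)$ be the Grassmannian of planes in $\bbp$, of dimension $3(n-1)$, and let $\calu$ be its tautological subbundle. The form $F$ defines a section of the rank $15$ bundle $\Sym^4\calu^*$. Its zero scheme $\Phi$ parametrizes the planes of $X$. We use two known results.

\begin{theorem}
\label{thm:known}
With this notation, the following statements hold.
\begin{enumerate}[i.]
\item \textup{(Debarre--Manivel \cite[Th\'eor\`eme 2.1]{DM98})} The scheme $\Phi$ is nonempty and smooth of dimension $3(n-6)$. It is irreducible if $n\geq7$.
\item \textup{(Hashimoto--Kadets \cite[Theorem 1.1 and \S 5]{HK22})} If $n=6$, then $\Phi$ consists of $3297280$ points, and the monodromy group of these planes, as the quartic varies, contains the alternating group.
\end{enumerate}
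\end{theorem}

\begin{lemma}
\label{lem:span}
The variety $\Phi$ is not contained in any hyperplane of $\bbp(\bigwedge^3V)$.
\end{lemma}

\begin{proof}
This is a computation with Bott's theorem, given in Appendix \ref{app:bott}.
\end{proof}

\begin{definition}
\label{def:uniform}
Let $K\subset\bbc$ be a finitely generated field containing the coefficients of $F$. A subset $\call\subset\Phi$ is a \emph{uniform family over $K$} if
\begin{enumerate}[i)]
\item any $r$ distinct members of $\call$ are linearly independent in $\bigwedge^3V$;
\item the affine coordinates of each member of $\call$ generate a field of transcendence degree $\dim\Phi$ over $K$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:uniform}
For every such $K$ there is a uniform family over $K$ that has $3297280$ members if $n=6$, and is infinite if $n\geq7$.
\end{proposition}

\begin{proof}
For $n=6$ take $\call=\Phi$. By Lemma \ref{lem:span}, some $r=56$ planes are linearly independent. The Galois group of the planes over the field generated by the coefficients of $F$ contains the monodromy group. So it is $56$-transitive, by Theorem \ref{thm:known}.ii. Since it preserves linear independence, i) holds. Condition ii) holds because $\Phi$ is finite.

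For $n\geq7$ choose the members one after another. At each stage, avoid the countably many proper closed subsets of $\Phi$ defined over the algebraic closure of $K$, and the spans of the sets of at most $r-1$ earlier members. These spans meet the irreducible variety $\Phi$ in proper closed subsets, by Lemma \ref{lem:span}. So the choice is always possible.
\end{proof}

The planes that meet a given linear subspace of codimension three form a hyperplane section of $G$. Condition i) therefore has the following consequence.

\begin{corollary}
\label{cor:few}
A linear subspace of $\bbp$ of codimension at least three meets fewer than $r$ members of a uniform family. \qed
\end{corollary}

\subsection{Tensors supported on planes}

Fix a point $x\in\bbp$ and put $\bar V:=V/\la x\ra$, a space of dimension $n+1$. If a plane $\Lambda$ does not contain $x$, then $\hat\Lambda$ maps isomorphically onto a subspace $\bar\Lambda\subset\bar V$. The next lemma adapts Castelnuovo's estimate for points in general position \cite[Chapter III]{ACGH85}.

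\begin{lemma}
\label{lem:rank}
Let $d\geq0$ and $g:=\lfloor n/3\rfloor$. Let $\calm$ be a set of at least $4^dr$ members of a uniform family, none of which contains $x$. For each $\Lambda\in\calm$, let $\sigma_\Lambda$ be a nonzero element of $\Sym^d\bar\Lambda$. Then the tensors $\sigma_\Lambda$ span a subspace of $\Sym^d\bar V$ of dimension at least $dg+1$.
\end{lemma}

\begin{proof}
The case $d=0$ is clear, and we proceed by induction with $d\geq1$. If $W\subset\bar V$ has dimension at most $n-2$, its preimage in $V$ has codimension at least three. Corollary \ref{cor:few} then gives
\begin{equation}
\label{eq:few}
\#\{\Lambda\in\calm\mid\bar\Lambda\cap W\neq0\}<r .
\end{equation}

Call a linear form on $\bar V$ \emph{special} if it vanishes on $g$ spaces $\bar\Lambda_1,\dots,\bar\Lambda_g$, with $\Lambda_j\in\calm$, whose sum is direct. Let $v\in\bar V$ be nonzero. Since $1+3(g-1)\leq n-2$, repeated use of \eqref{eq:few} gives $\Lambda_1,\dots,\Lambda_g\in\calm$ such that the sum $\la v\ra+\bar\Lambda_1+\dots+\bar\Lambda_g$ is direct. So some special form is nonzero at $v$. The special forms therefore span $\bar V^*$, and we may pick three linearly independent ones, $\ell_1,\ell_2,\ell_3$.

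Let $\iota_i\colon\Sym^d\bar V\to\Sym^{d-1}\bar V$ be contraction with $\ell_i$. The common kernel of the $\ell_i$ has dimension $n-2$. By \eqref{eq:few}, these forms restrict to a basis of $\bar\Lambda^*$ for all but fewer than $r$ planes of $\calm$. For each plane with this property, some $\iota_i\sigma_\Lambda\in\Sym^{d-1}\bar\Lambda$ is nonzero, by Euler's formula. Since $4^dr-r\geq3\cdot4^{d-1}r$, there is an index $i$ such that $\iota_i\sigma_\Lambda\neq0$ for at least $4^{d-1}r$ planes.

Let $\Sigma$ be the span of all the $\sigma_\Lambda$. By induction, $\dim\iota_i(\Sigma)\geq(d-1)g+1$. The kernel of $\iota_i$ on $\Sigma$ contains the tensors $\sigma_{\Lambda_1},\dots,\sigma_{\Lambda_g}$ attached to the special form $\ell_i$. These are linearly independent, because $d\geq1$ and the sum of the $\bar\Lambda_j$ is direct. Hence $\dim\Sigma\geq dg+1$.
\end{proof}

\section{The ellipticity of a general quartic}
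\label{sec:main}

\begin{theorem}
\label{thm:main}
A general quartic hypersurface $X\subset\bbp^{n+1}$ of dimension $n\geq6$ is algebraically elliptic.
\end{theorem}

\subsection{A moving lemma for planes}

We study first order variations of the equation, as is customary for subvarieties of generic hypersurfaces; see for example \cite{Voi96}. It is convenient to express them through derivations of the field $\bbc$, which act on vectors and forms coefficient by coefficient.

For a subfield $L\subset\bbc$, let $\Der_L(\bbc)$ be the complex vector space of derivations $\bbc\to\bbc$ that vanish on $L$. In characteristic zero, every derivation from a subfield into $\bbc$ extends to $\bbc$. So, for any $a\in\bbc^m$, the subspace
\begin{equation}
\label{eq:der}
D_L(a):=\{\delta a\mid\delta\in\Der_L(\bbc)\}\subset\bbc^m
\quad\text{has dimension}\quad \operatorname{trdeg}_LL(a).
\end{equation}

\begin{proposition}
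\label{prop:moving}
Let $X$ be a generic complex quartic of dimension $n\geq6$, and let $x\in X$ be any point. Let $K\subset\bbc$ be a finitely generated field containing the coefficients of $F$ and the affine coordinates of $x$, and let $\call$ be a uniform family over $K$. Then fewer than $257r$ members of $\call$ fail to be admissible at $x$.
\end{proposition}

\begin{proof}
After permuting coordinates, we may represent $x$ by a vector whose first coordinate is $1$. Let $\kappa\subset K$ be the field generated by the coordinates of $x$ and the coefficients of $F_{1,x}$, $F_{2,x}$ and $F_{3,x}$. Let
\[
A:=\{P\in\Sym^4V^*\mid\partial_xP=0\}=\Sym^4\bar V^*
\]
be the space of quartic cones with vertex $x$.

\begin{claim}
\label{cl:one}
There is a subspace $A_0\subset A$ of codimension at most $n$ such that every $P\in A_0$ has the form $P=\delta F$ with $\delta\in\Der_\kappa(\bbc)$.
\end{claim}

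The coefficients of $F$ are algebraically independent. So there is a $\bbc$-linear map $P\mapsto\delta_P$ from $A$ to $\Der_\bbq(\bbc)$ such that $\delta_PF=P$. Applying $\delta_P$ to the equation $F(x)=0$ gives
\[
P(x)+dF_x(\delta_Px)=0 .
\]
Since $P(x)=0$, the vector $\delta_Px$ lies in $\hat\bbt_x$. Its first coordinate is zero, so it lies in a fixed space of dimension $n$. Hence
\[
A_0:=\{P\in A\mid\delta_Px=0\}
\]
has codimension at most $n$ in $A$. For $P\in A_0$ and $j\geq1$ we have $\delta_P(\partial_x^jF)=\partial_x^jP=0$. Thus $\delta_P$ kills the generators of $\kappa$, and Claim \ref{cl:one} is proved.

\begin{claim}
\label{cl:two}
If $\Lambda\in\call$ meets $Y_x$, then the restriction map $A_0\to\Sym^4\hat\Lambda^*$ is not surjective.
\end{claim}

Choose a standard affine chart of $G$ containing $\Lambda$, and let $a\in\bbc^m$ be the coordinates of $\Lambda$, where $m=3(n-1)$. In this chart, the restriction of a quartic form $P$ to a plane is given by a map $\rho(P,a)\in\bbc^{15}$ that is linear in $P$ and polynomial in $a$, with rational coefficients. Let
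\[
J:=\frac{\partial\rho}{\partial a}(F,a)\colon\bbc^m\longrightarrow\bbc^{15}.
\]
Its kernel is $T_\Lambda\Phi$, which has dimension $m-15$ by Theorem \ref{thm:known}.i. Since $\rho(F,a)=0$, every derivation $\delta$ of $\bbc$ satisfies
\begin{equation}
\label{eq:vary}
\rho(\delta F,a)+J(\delta a)=0 .
\end{equation}
In particular $D_K(a)\subset\ker J$. By \eqref{eq:der} and Definition \ref{def:uniform}, these two spaces have the same dimension. Therefore
\[
\ker J=D_K(a)\subset D_\kappa(a).
\]

By Lemma \ref{lem:polars}, the set $Y_x$ has codimension three in $\bbp$. The planes meeting it thus form a proper closed subset of $G$, and this subset is defined over $\kappa$. It contains $\Lambda$, so $\dim D_\kappa(a)<m$ by \eqref{eq:der}. Since $D_\kappa(a)$ contains $\ker J$, we get $\dim J(D_\kappa(a))<15$. Claim \ref{cl:one} and \eqref{eq:vary} show that $\rho(P,a)\in J(D_\kappa(a))$ for all $P\in A_0$. This proves Claim \ref{cl:two}.
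\smallskip

Now let $\calm$ be the set of planes in $\call$ that meet $Y_x$ and do not contain $x$. Let $A_0^\perp\subset\Sym^4\bar V$ be the annihilator of $A_0$, so that $\dim A_0^\perp\leq n$. By Claim \ref{cl:two}, for each $\Lambda\in\calm$ there is a nonzero tensor
\[
\sigma_\Lambda\in A_0^\perp\cap\Sym^4\bar\Lambda .
\]
Write $n=3g+\epsilon$ with $0\leq\epsilon\leq2$. Since $n\geq6$, we have $g\geq2\geq\epsilon$, and so $4g+1>n$. Lemma \ref{lem:rank} with $d=4$ now shows that $\#\calm<256r$. Finally, fewer than $r$ members of $\call$ contain $x$, by Corollary \ref{cor:few}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Consider the following condition on a quartic $X$.
\begin{quote}
$(\star)$\ \ The hypersurface $X$ is smooth, and for every $x\in X$ and every hyperplane $H$ of $\bbt_x$ through $x$ there is a plane $\Lambda\subset X$, admissible at $x$, such that $\Lambda\cap\bbt_x\not\subset H$.
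\end{quote}
By Proposition \ref{prop:criterion} with $Z=\emptyset$, condition $(\star)$ implies that $X$ is algebraically elliptic. By Chevalley's theorem it is a constructible condition on $F$, defined over $\bbq$. So it suffices to verify $(\star)$ for a generic complex quartic.

Let $x$ and $H$ be given, choose $K$ as in Proposition \ref{prop:moving}, and let $\call$ be a uniform family over $K$ as in Proposition \ref{prop:uniform}. Fewer than $257r$ members of $\call$ are not admissible at $x$.

Next choose a hyperplane $M$ of $H$. It has codimension three in $\bbp$. If $\Lambda$ is admissible at $x$ and the line $\Lambda\cap\bbt_x$ lies in $H$, then this line meets $M$. By Corollary \ref{cor:few}, this happens for fewer than $r$ members of $\call$.

Altogether we have excluded fewer than $258r$ planes. For $n\geq7$ the family $\call$ is infinite, and for $n=6$ we have
\[
258r=14448<3297280=\#\call .
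\]
In both cases some plane of $\call$ has the required properties. \qed

\begin{corollary}
\label{cor:conseq}
Let $X$ be a general quartic of dimension $n\geq6$.
\begin{enumerate}[i.]
\item For every field $L\supset\Bbbk$ and every $x\in X(L)$, there is an $L$-morphism $\bba^n_L\to X_L$ that sends $0$ to $x$ and is \'etale at $0$. In particular, every $R$-equivalence class in $X(L)$ is Zariski dense.
\item If $\Bbbk=\bbc$, there is a morphism $\bba^n\to X$ whose \'etale locus maps onto $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
For i., restrict a dominating spray to the $L$-vector space $E_x$, and then to a complement of the kernel of its differential at $0$. Statement ii.\ holds for every smooth complete algebraically elliptic complex variety of dimension $n$, by \cite[Theorem 1.6]{For17}.
\end{proof}

\begin{remark}
\label{rem:fermat}
Condition $(\star)$ fails for some smooth quartics. On the Fermat quartic take $x=(1:\zeta:0:\cdots:0)$ with $\zeta^4=-1$. The three polars of $x$ are forms in the first two variables, and they all vanish at $(1,\zeta)$. So $Y_x=\bbt_x$, and no plane is admissible at $x$. We do not know whether this quartic is algebraically elliptic.
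\end{remark}

\section{Complements of subsets of codimension two}
\label{sec:compl}

In higher dimensions the planes move freely inside $X$ itself. This gives a stronger conclusion under two explicit hypotheses, by an argument that does not use Sections \ref{sec:planes} and \ref{sec:main}. The field $\Bbbk$ is again any algebraically closed field of characteristic zero.

\begin{theorem}
\label{thm:removal}
Let $X=\{F=0\}\subset\bbp^{n+1}$ be a smooth quartic such that
\begin{enumerate}[a.]
\item $X$ contains a plane on which the partial derivatives of $F$ span all cubic forms;
\item $\dim(X\cap Y_x)=n-3$ for every $x\in X$.
\end{enumerate}
Then $X\setminus Z$ is algebraically elliptic for every closed subset $Z\subset X$ of codimension at least two.
\end{theorem}

\begin{proof}
The planes satisfying a.\ form an open subset of the scheme of planes of $X$. For such a plane $\Lambda$, the map
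\[
V/\hat\Lambda\longrightarrow\Sym^3\hat\Lambda^*,\qquad w\longmapsto\partial_wF|_\Lambda,
\]
is surjective, which forces $n\geq11$. The differential at $\Lambda$ of the equations of the scheme of planes is
\[
J\colon\hat\Lambda^*\otimes V/\hat\Lambda\longrightarrow\Sym^4\hat\Lambda^*,
\qquad \ell\otimes w\longmapsto\ell\cdot\partial_wF|_\Lambda .
\]
This map is surjective too, so our open subset is smooth. Let $\Phi^\circ$ be one of its components, and let $\mathcal P\to\Phi^\circ$ be the universal plane.

We claim that the evaluation map $\mathcal P\to X$ is smooth. Let $p\in\Lambda$ and $w\in\hat\bbt_p$. Choose a basis $\ell_0,\ell_1,\ell_2$ of $\hat\Lambda^*$ with $\ell_0(p)=1$ and $\ell_1(p)=\ell_2(p)=0$. The quartic form $\ell_0\,\partial_wF|_\Lambda$ vanishes at $p$. By a., it can be written as
\[
\ell_1\,\partial_{w_1}F|_\Lambda+\ell_2\,\partial_{w_2}F|_\Lambda
\]
for suitable vectors $w_1,w_2$. Then $\ell_0\otimes w-\ell_1\otimes w_1-\ell_2\otimes w_2$ lies in $\ker J=T_\Lambda\Phi^\circ$ and sends $p$ to $w$ modulo $\hat\Lambda$. So the differential of the evaluation map is surjective, as claimed.

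It follows that, for any closed subset $W\subset X$ of codimension at least $j$,
\begin{equation}
\label{eq:transv}
\dim(\Lambda\cap W)\leq2-j\qquad\text{for general }\Lambda\in\Phi^\circ,
\end{equation}
where a set of negative dimension is empty. Fix $x\in X\setminus Z$ and a hyperplane $H$ of $\bbt_x$ through $x$. We check that a general $\Lambda\in\Phi^\circ$ satisfies the three conditions of Proposition \ref{prop:criterion}.
\begin{enumerate}[i.]
\item By b.\ and \eqref{eq:transv}, the plane $\Lambda$ is admissible at $x$.
\item Let $M$ be a hyperplane of $H$. It has dimension $n-2>n/2$, so it does not lie in the smooth quartic $X$. Hence $X\cap M$ has codimension three in $X$, and $\Lambda\cap M=\emptyset$ by \eqref{eq:transv}. The line $\Lambda\cap\bbt_x$ is therefore not contained in $H$.
\item Let $N$ be the union of the lines joining $x$ to the points of $Z$. Its components are cones with vertex $x$, of dimension at most $n-1$. A component that lies in $X$ also lies in $Y_x$, and so has dimension at most $n-3$. Thus $X\cap N$ has codimension at least two in $X$, and $\Lambda\cap N$ is finite by \eqref{eq:transv}. Every point of $\la x,\Lambda\ra\cap Z$ lies on one of the finitely many lines joining $x$ to $\Lambda\cap N$. None of these lines is contained in $Z$, because $x\notin Z$. So $\la x,\Lambda\ra\cap Z$ is finite. \qedhere
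\end{enumerate}
\end{proof}

\begin{corollary}
\label{cor:removal}
Let $X$ be a general quartic hypersurface of dimension $n\geq11$. Then $X\setminus Z$ is algebraically elliptic for every closed subset $Z\subset X$ of codimension at least two.
\end{corollary}

\begin{proof}
Hypothesis b.\ holds by Lemma \ref{lem:polars}. The pairs $(F,\Lambda)$ with $F|_\Lambda=0$ form a vector bundle over the Grassmannian, and this irreducible variety dominates the space of quartics by Theorem \ref{thm:known}.i. The spanning condition in a.\ is open on it. It is satisfied by $F=\sum_{i=1}^{10}z_{2+i}\,\mu_i$ and $\Lambda=\{z_3=\dots=z_{n+1}=0\}$, where $\mu_1,\dots,\mu_{10}$ are the cubic monomials in $z_0,z_1,z_2$. Hence a general quartic satisfies a.
\end{proof}

Hassett and Tschinkel asked whether potential density of integral points survives the removal of a subset of codimension two \cite[Problem 2.13]{HT01}. For the quartics above it does.

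\begin{corollary}
Let $X$ be a smooth quartic over a number field that satisfies a.\ and b.\ over $\overline\bbq$, and let $Z\subset X$ be closed of codimension at least two. Then integral points on $X\setminus Z$ are potentially dense.
\end{corollary}

\begin{proof}
A fiber of a dominating spray gives a dominant morphism from an affine space to $X\setminus Z$ over $\overline\bbq$. It extends to a morphism of models over the ring of $S$-integers of some number field. The $S$-integral points of the affine space are Zariski dense, and hence so are their images.
\end{proof}

\appendix

\section{Proofs of two lemmas}

\subsection{Proof of Lemma \ref{lem:polars}}
\label{app:polars}

Fix $x\in\bbp$ and choose coordinates $u,z_1,\dots,z_{n+1}$ in which $x=(1:0:\cdots:0)$. A quartic form vanishing at $x$ can be written as
\[
F=u^3f_1+u^2f_2+uf_3+f_4,
\]
where $f_j$ is a form of degree $j$ in the $z_i$. The set $Y_x$ is the cone over $\{f_1=f_2=f_3=0\}\subset\bbp^n$, and $X\cap Y_x$ is the cone over $\{f_1=\dots=f_4=0\}$. Both have the asserted dimensions if $f_1,\dots,f_4$ is a regular sequence.

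Suppose that $f_1,\dots,f_{j-1}$ is a regular sequence. Each component of its zero set in $\bbp^n$ has dimension $n-j+1$, and so has a finite linear projection onto $\bbp^{n-j+1}$. Vanishing on such a component therefore imposes at least $\binom{n+1}{j}$ independent linear conditions on $f_j$. This number is at least $n+1$ for $1\leq j\leq4\leq n$.

Thus the forms for which the sequence is not regular have codimension at least $n+1$ among the quartic forms vanishing at $x$. They have codimension at least $n+2$ among all quartic forms. Since $x$ varies in a space of dimension $n+1$, a general quartic has no such point. \qed

\subsection{Proof of Lemma \ref{lem:span}}
\label{app:bott}

We combine the Koszul complex with Bott's theorem, following the method of \cite{DM98}. Put $\mathcal E:=\Sym^4\calu$. Since $\Phi$ is reduced, it suffices to prove that $H^0(G,\mathcal I_\Phi(1))=0$. The scheme $\Phi$ has codimension $15$, so the Koszul complex
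\[
0\to\textstyle\bigwedge^{15}\mathcal E\to\cdots\to\bigwedge^2\mathcal E\to\mathcal E\to\mathcal I_\Phi\to0
\]
is exact. It is therefore enough to show that
\begin{equation}
\label{eq:vanish}
H^{i-1}\big(G,(\textstyle\bigwedge^i\mathcal E)(1)\big)=0\qquad\text{for }1\leq i\leq15 .
\end{equation}

The bundle $\bigwedge^i\mathcal E$ is a direct sum of Schur powers $S_\lambda\calu$. Each $\lambda=(\lambda_1\geq\lambda_2\geq\lambda_3)$ that occurs is a weight of $\bigwedge^i\Sym^4\bbc^3$, and hence is the sum of the exponent vectors of $i$ distinct quartic monomials in three variables. Twisting by $\calo(1)=(\det\calu)^{-1}$ subtracts $1$ from each $\lambda_j$. By Bott's theorem \cite[Corollary 4.1.9]{Wey03}, the cohomology of $(S_\lambda\calu)(1)$ is governed by the sequence
\[
(n+1,\ n,\ \dots,\ 3,\ \lambda_1+1,\ \lambda_2,\ \lambda_3-1).
\]
All cohomology vanishes if an entry is repeated. Otherwise it is concentrated in one degree, equal to the number of pairs of entries that appear in increasing order.

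Suppose that $H^{i-1}(G,(S_\lambda\calu)(1))\neq0$. Then each of the three numbers $\lambda_1+1>\lambda_2>\lambda_3-1$ is either at least $n+2$ or at most $2$. If exactly $j$ of them are at least $n+2$, then $i=j(n-1)+1$. We exclude each value of $j$.
\begin{enumerate}[a.]
\item If $j=0$, then $i=1$ and $\lambda_1+1\leq2$. But $i=1$ forces $\lambda=(4,0,0)$.
\item If $j=1$, then $i=n\geq6$ and $\lambda_2\leq2$, so $\lambda_2+\lambda_3\leq4$. Exactly $e+1$ quartic monomials have degree $e$ in the last two variables, for $0\leq e\leq4$. Hence $\lambda_2+\lambda_3\geq0+2\cdot1+3\cdot2=8$.
\item If $j=2$, then $i=2n-1\geq11$ and $\lambda_3\leq3$. Five quartic monomials have degree $0$ in the last variable and four have degree $1$. Hence $\lambda_3\geq4\cdot1+2\cdot2=8$.
\item If $j=3$, then $i=3n-2\geq16$.
\end{enumerate}
Each case is impossible, and \eqref{eq:vanish} follows. \qed

\end{document}
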